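\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\fw}{\,\overrightarrow{C}\,}
\newcommand{\bw}{\,\overleftarrow{C}\,}

\begin{document}

\title{On a Conjecture of Brouwer and Haemers Involving the Hamiltonicity of Strongly Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove a conjecture of Brouwer and Haemers from 2008: every connected strongly regular graph other than the Petersen graph has a Hamiltonian cycle. The conjecture was known for graphs with at most $98$ vertices and, by a theorem of Pyber, for graphs whose order exceeds a very large constant.

We start from the disconnecting set determined by a longest cycle and construct pairs of large vertex sets with no edges between them. These pairs are then ruled out by the eigenvalues. The argument also covers parameter sets for which the existence of a graph is open, such as $(99,14,1,2)$, $(400,21,2,1)$ and $(3250,57,0,1)$.
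\end{abstract}

\section{Introduction}\label{sec:intro}

Strongly regular graphs come from finite geometries, designs, codes and permutation groups, and there are far too many of them to classify (see \cite[Chapter 9]{BH1}). A recurring question about them is which graph theoretic properties follow from the regularity conditions alone.

By a $(v,k,\lambda,\mu)$-SRG we mean a $k$-regular graph of order $v$, neither complete nor edgeless, in which the number of common neighbors of two distinct vertices is $\lambda$ when they are adjacent and $\mu$ when they are not. A graph is Hamiltonian if some cycle passes through all its vertices.

One property that does follow from the regularity conditions is high connectivity. Brouwer and Mesner \cite{BM} showed that at least $k$ vertices must be deleted to disconnect a connected $(v,k,\lambda,\mu)$-SRG. Brouwer \cite{Br1} asked how many must be deleted if no singleton components are allowed. This was studied by Cioab\u{a}, Kim and Koolen \cite{CKK}, and later in \cite{CKL,ZL}. A main tool in that work is an eigenvalue bound of Haemers \cite{H1} on the sizes of two vertex sets with no edges between them.

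High connectivity is closely tied to long cycles. Chv\'{a}tal and Erd\H{o}s \cite{CE} proved that a graph on at least three vertices is Hamiltonian if its vertex-connectivity is at least the size of its largest coclique. Together with the theorem of Brouwer and Mesner, this shows that many strongly regular graphs are Hamiltonian. The Petersen graph is not, and Brouwer and Haemers proposed that it is the only exception.

\begin{conj}[Brouwer and Haemers \cite{BH2}]\label{conjBH}
The Petersen graph is the only connected strongly regular graph that is not Hamiltonian.
\end{conj}

Brouwer and Haemers \cite{BH2} verified the conjecture for $v\leq 98$. Pyber \cite{Py} proved it for all sufficiently large $v$, using a theorem of Krivelevich and Sudakov \cite{KS} on pseudo-random graphs. He described the resulting bound on $v$ as astronomical and singled out the case $v\geq 1000$ as a challenge. Dragani\'{c}, Montgomery, Munh\'{a} Correia, Pokrovskiy and Sudakov \cite{DMMPS} have since shown that a regular graph is Hamiltonian if its degree exceeds the absolute values of its other eigenvalues by a large constant factor. This does not settle the conjecture, since that factor is only $7/2$ for a $(99,14,1,2)$-SRG. Even the special case of rank $3$ graphs has remained open. Du and Yao \cite{DY} have recently begun to treat those graphs family by family.

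In this paper, we prove Conjecture \ref{conjBH}.

\begin{thm}\label{main}
Every connected strongly regular graph other than the Petersen graph is Hamiltonian.
\end{thm}

In particular, the Petersen graph is the only connected non-Hamiltonian rank $3$ graph.

Our proof begins as in \cite{CE}, with a longest cycle $C$ and a component of the graph obtained by deleting $C$. The neighbors of this component form a disconnecting set, and their successors on $C$ form a coclique. Like Fraisse \cite{Fra}, we use the fact that cocliques have large neighborhoods, and we modify paths by the rotations of P\'{o}sa \cite{Po}. The usual difficulty with rotations is that each one reverses part of the path, so that rotations at the two ends interfere. Our main step (Lemma \ref{key}) avoids this by using paths that run through all the segments of $C$ in the same direction. Exchanges that preserve direction are familiar from work on directed Hamiltonian cycles (see \cite{Fri}). Here they force many chords of $C$ to stay inside prescribed arcs, and two such arcs yield two sets that violate the bound of Haemers.

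The sections are arranged as follows. In Section~\ref{sec:general}, we collect the facts we need about strongly regular graphs. In Section~\ref{sec:cycles}, we study longest cycles and obtain a sufficient condition for Hamiltonicity. In Section~\ref{sec:mu2}, we apply it to the graphs with $\mu\geq 2$. In Section~\ref{sec:mu1}, we apply it to the graphs with $\mu=1$, where it leaves only the parameter set $(400,21,2,1)$. That case needs one further rotation and is settled in Section~\ref{sec:400}. Section~\ref{sec:final} contains some remarks and open questions.

\section{Disconnecting sets and cocliques in strongly regular graphs}\label{sec:general}

For undefined notions and for the standard facts in this paragraph, see \cite{BH1}. Throughout, $G$ is a connected $(v,k,\lambda,\mu)$-SRG with vertex set $V$, so $k\geq 2$ and $\mu\geq 1$. We write its distinct eigenvalues as $k>r>-m$, where $r\geq 0$ and $0<m\leq k$. They satisfy
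\begin{equation}\label{par}
k=\mu+rm,\qquad \lambda=\mu+r-m,\qquad
v=\frac{(k-r)(k+m)}{\mu}=1+k+\frac{k(k-\lambda-1)}{\mu}.
\end{equation}
The multiplicity of $-m$ is
\begin{equation}\label{mult}
g=\frac{r(v-1)+k}{r+m}.
\end{equation}
Both $r$ and $m$ are integers, except possibly when $G$ is a conference graph, that is, a $(4\mu+1,2\mu,\mu-1,\mu)$-SRG. By Hoffman's bound, a coclique of $G$ has at most $vm/(k+m)$ vertices.

For $X\subseteq V$, let $\Gamma(X)$ be the set of all vertices having a neighbor in $X$. This set may meet $X$. We say that two sets $A,B\subseteq V$ are {\em unjoined} if no vertex of $A$ is adjacent to a vertex of $B$. Unjoined sets need not be disjoint.

We will use the following two results.

\begin{thm}[Brouwer and Mesner \cite{BM}]\label{BMthm}
The vertex-connectivity of a connected $(v,k,\lambda,\mu)$-SRG is $k$.
\end{thm}

\begin{thm}[Brouwer and Haemers \cite{BH2}]\label{BHthm}
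A connected strongly regular graph with at most $98$ vertices is Hamiltonian or is the Petersen graph.
\end{thm}

We call $G$ a {\em counterexample} if it is neither Hamiltonian nor the Petersen graph. The next lemma restricts the parameters of such a graph. The way it combines connectivity with Hoffman's bound goes back to \cite{BH2}.

\begin{lem}\label{reduce}
If $G$ is a counterexample, then $v\geq 99$, the numbers $r$ and $m$ are integers, $\mu+1\leq m\leq \mu+r$ and $r\geq 2$. If in addition $\mu\leq 3$, then $r\geq 3$.
\end{lem}
\begin{proof}
Theorem \ref{BHthm} gives $v\geq 99$. If $m\leq \mu$, then every coclique has at most $vm/(k+m)=m(k-r)/\mu\leq k$ vertices. In that case $G$ is Hamiltonian by Theorem \ref{BMthm} and the Chv\'{a}tal--Erd\H{o}s theorem. Thus $m>\mu$.

A conference graph has $m(m-1)=\mu$, so $m>\mu$ would force $m<2$, $\mu=1$ and $v=5$. Hence $r$ and $m$ are integers. As $\lambda\geq 0$, we get $\mu+1\leq m\leq \mu+r$.

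If $r=1$, then $m=\mu+1$, $k=2\mu+1$, $v=6\mu+4$ and $g=8-12/(\mu+2)$. This gives $\mu\leq 10$ and $v\leq 64$, a contradiction. If $r=2$, then $k\leq 3\mu+4$. For $\mu=1,2,3$, equation \eqref{par} then gives $v\leq 50,56,66$ respectively, again a contradiction.
\end{proof}

Put $\rho=\max(r,m)$ and
\begin{equation*}
\beta(G)=\frac{\rho+m}{2k-\rho+m}.
\end{equation*}
Since $(\rho-m)(k-\rho)\geq 0$ and $k>rm$, for $r>0$ we have
\begin{equation}\label{betabnd}
\beta(G)\leq \frac{\rho}{k}<\frac{1}{\min(r,m)}.
\end{equation}
The following is the bound of Haemers mentioned in the introduction. We include a proof because our sets may intersect.

\begin{lem}[cf.\ Haemers \cite{H1}]\label{haemersbnd}
Let $\beta\geq \beta(G)$. If $A$ and $B$ are unjoined, $|A|=xv$ and $|B|=yv$, then $xy\leq \beta^2(1-x)(1-y)$. Equivalently,
\begin{equation*}
y\leq h_\beta(x):=\frac{\beta^2(1-x)}{x+\beta^2(1-x)}.
\end{equation*}
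\end{lem}
\begin{proof}
Let $M$ be the adjacency matrix of $G$ minus $\frac{\rho-m}{2}I$. The all-one vector is an eigenvector of $M$ with eigenvalue $k-\frac{\rho-m}{2}$. On its orthogonal complement, the eigenvalues of $M$ have absolute value at most $\frac{\rho+m}{2}$. Decomposing the characteristic vectors $\chi_A$ and $\chi_B$ accordingly, we obtain
\begin{equation*}
0\geq -\frac{\rho-m}{2}|A\cap B|=\chi_A^tM\chi_B\geq \Big(k-\frac{\rho-m}{2}\Big)xyv-\frac{\rho+m}{2}\,v\sqrt{x(1-x)y(1-y)}.
\end{equation*}
This gives the stated inequality.
\end{proof}

Note that $h_\beta$ is decreasing on $[0,1]$.

Let $\gamma(t)$ be the minimum of $|\Gamma(X)|$ over all cocliques $X$ of size $t$. We only use this notation for $t\leq k$ in non-Hamiltonian graphs, where such cocliques exist by Lemma \ref{attach} below. The function $\gamma$ is non-decreasing. Any two vertices of a coclique have $\mu$ common neighbors, so inclusion and exclusion gives
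\begin{equation}\label{incl}
\gamma(t)\geq tk-\mu\binom{t}{2}.
\end{equation}

\section{Longest cycles}\label{sec:cycles}

In this section, $G$ is not Hamiltonian. Fix a longest cycle $C$ of $G$ and an orientation of $C$. For $x\in V(C)$, let $x^+$ and $x^-$ be the successor and the predecessor of $x$ on $C$. For $x\notin V(C)$, put $x^+=x^-=x$. Thus $x\mapsto x^+$ and $x\mapsto x^-$ are permutations of $V$, and we write $X^+$ and $X^-$ for the images of a set $X$.

For $x,y\in V(C)$, let $x\fw y$ be the path from $x$ to $y$ that follows the orientation of $C$, and let $C[x,y]$ be its vertex set. Let $x\bw y$ be the path from $x$ to $y$ that goes against the orientation. Both paths consist of one vertex when $x=y$.

Call a path {\em long} if it contains every vertex of $C$ and at least one other vertex. By the choice of $C$, the ends of a long path are not adjacent. Now let $P$ be a long path from $x$ to $y$ and let $z$ be a neighbor of $x$. We will use two observations.
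\begin{enumerate}
\item[(R1)] If $z$ is not on $P$, then $z$ is not adjacent to $y$.
\item[(R2)] If $z$ is on $P$, then the vertex $z^*$ preceding $z$ on $P$ is not adjacent to $y$.
\end{enumerate}
For (R1), add the edge $zx$ to $P$. For (R2), replace the edge $z^*z$ by $xz$, which is P\'{o}sa's rotation. The result is a long path to $y$ from $z$ or from $z^*$, respectively.

Let $H$ be a component of $G\setminus V(C)$, and let $U$ be the set of vertices of $C$ having a neighbor in $H$. For distinct $u,u'\in U$, we write $uHu'$ for a path from $u$ to $u'$ whose interior is non-empty and lies in $H$.

\begin{lem}[cf.\ Chv\'{a}tal and Erd\H{o}s \cite{CE}]\label{attach}
The sets $U^+$ and $U^-$ are cocliques, both are disjoint from $U$, and $|U|\geq k$.
\end{lem}
\begin{proof}
If $u,u^+\in U$, then replacing the edge $uu^+$ by $uHu^+$ gives a longer cycle. So $U^+$ and $U^-$ are disjoint from $U$. For distinct $u,u'\in U$, the path $u^+\fw u'Hu\bw (u')^+$ is long. Hence $U^+$ is a coclique, and by symmetry so is $U^-$. Finally, $U$ separates $H$ from the non-empty set $U^+$, and Theorem \ref{BMthm} gives $|U|\geq k$.
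\end{proof}

Let $a$ and $b$ be distinct vertices of $U$. Define $F(a,b)$ to be the set of vertices $w$ for which there exists $u\in U\cap C[a,b^-]$ such that
\begin{equation*}
w\sim u^+,\qquad\text{and}\qquad w\in C[u^+,b]\ \text{ or }\ w\notin V(C).
\end{equation*}
We call $u$ a {\em witness} for $w$, and we put
\begin{equation*}
L(a,b)=F(a,b)^-.
\end{equation*}
By Lemma \ref{attach}, $F(a,b)$ does not meet $H$. Also, for $u\in U\cap C[a,b^-]$ we have $u^+\neq b$, so taking $w=u^{++}$ shows that $u^+\in L(a,b)$.

\begin{lem}\label{twoarcs}
The sets $L(a,b)$ and $L(b,a)$ are unjoined.
\end{lem}
\begin{proof}
Let $w\in F(a,b)$ and $w'\in F(b,a)$ have witnesses $u$ and $u'$. These witnesses lie in disjoint arcs, so $u\neq u'$. If $w$ and $w'$ are on $C$, then the four sets $C[u^+,w^-]$, $C[w,u']$, $C[(u')^+,(w')^-]$ and $C[w',u]$ partition $V(C)$. Therefore
\begin{equation}\label{twopath}
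w^-\bw u^+\ \ w\fw u'\,H\,u\bw w'\ \ (u')^+\fw (w')^-
\end{equation}
is a long path from $w^-$ to $(w')^-$.

If $w\notin V(C)$, replace the part of \eqref{twopath} before $H$ by $w\ u^+\fw u'$. If $w'\notin V(C)$, replace the part after $H$ by $u\bw (u')^+\ w'$. When both replacements are made, we have $w\neq w'$, since otherwise they would produce a cycle longer than $C$. In every case we obtain a long path from $w^-$ to $(w')^-$.
\end{proof}

The next lemma is the main step of the proof. It allows us to show that $L(a,b)$ is large whenever $C[a,b]$ contains many vertices of $U$.

\begin{lem}\label{key}
Let $c,d\geq 1$, and let $a=u_1,u_2,\dots,u_{d+c}=b$ be distinct vertices of $U$ appearing in this order on $C$. Then there are unjoined sets $A$ and $B$ such that
\begin{equation*}
|A|\geq \gamma(c)-d\qquad\text{and}\qquad |L(a,b)|\geq \gamma(d)-d-|B|.
\end{equation*}
\end{lem}
\begin{proof}
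Let $W=\{u_1,\dots,u_d\}$, $X=W^+$ and $Y=\{u_{d+1}^-,\dots,u_{d+c}^-\}$. By Lemma \ref{attach}, $X$ and $Y$ are cocliques of sizes $d$ and $c$. Put
\begin{equation*}
A=\big(\Gamma(Y)\setminus W\big)^+,\qquad B=\big(\Gamma(X)\setminus (W\cup F(a,b))\big)^+.
\end{equation*}
Both inequalities are clear, as $|L(a,b)|=|F(a,b)|$. It remains to show that $z^+$ is not adjacent to $w^+$ whenever $z\in\Gamma(Y)\setminus W$ and $w\in \Gamma(X)\setminus (W\cup F(a,b))$.

Choose $i\leq d<j$ with $w\sim u_i^+$ and $z\sim u_j^-$. Since $w\notin F(a,b)$ and $w\neq u_i$, we have $w\in C[b^+,u_i^-]$. Hence $C[u_i^+,u_j^-]$, $C[u_j,w]$ and $C[w^+,u_i]$ partition $V(C)$, and
\begin{equation*}
P=u_j^-\bw u_i^+\ \ w\bw u_j\,H\,u_i\bw w^+
\end{equation*}
is a long path from $u_j^-$ to $w^+$. It runs through all three segments against the orientation of $C$. Thus every vertex $x$ of $C$ other than $u_j^-$, $w$ and $u_i$ is preceded on $P$ by $x^+$.

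The vertex $z$ is a neighbor of the first vertex $u_j^-$ of $P$. It differs from $u_j^-$ and from $u_i$, and it is not in $H$ because $u_j^-\notin U$. We have three cases.
\begin{enumerate}
\item If $z\notin V(C)$, then $z$ is not on $P$, and $z^+=z$ is not adjacent to $w^+$ by (R1).
\item If $z\in V(C)$ and $z\neq w$, then $z^+$ is not adjacent to $w^+$ by (R2).
\item If $z=w$, then $z^+=w^+$, and no vertex is adjacent to itself.\qedhere
\end{enumerate}
\end{proof}

We now combine these two lemmas with the eigenvalue bound. From here to the end of Section~\ref{sec:mu1}, we take
\begin{equation}\label{cdef}
c=\left\lceil \frac{k-1}{4}\right\rceil,\qquad\text{so that}\qquad \frac{k-1}{4}\leq c\leq \frac{k+2}{4}.
\end{equation}

\begin{prop}\label{criterion}
Let $G$ be a connected non-Hamiltonian $(v,k,\lambda,\mu)$-SRG. If $\beta\geq\beta(G)$ and $\gamma(c)-c\geq pv$ with $p>0$, then
\begin{equation}\label{crit}
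p\leq \frac{\beta}{1+\beta}+h_\beta(p).
\end{equation}
\end{prop}
\begin{proof}
As $|U|\geq k\geq 4c-2$, we can choose distinct vertices $u_1,\dots,u_{4c-2}$ of $U$ in this order on $C$. Let $a=u_1$ and $b=u_{2c}$. Apply Lemma \ref{key} with $d=c$ to each of the sequences $u_1,\dots,u_{2c}$ and $u_{2c},\dots,u_{4c-2},u_1$. In both cases $|A|\geq pv$, so Lemma \ref{haemersbnd} gives $|B|\leq h_\beta(p)v$. Thus $L(a,b)$ and $L(b,a)$ both have at least $(p-h_\beta(p))v$ vertices.

These two sets are unjoined by Lemma \ref{twoarcs}. By Lemma \ref{haemersbnd}, the smaller one has size $xv$ with $x\leq \beta(1-x)$, that is, $x\leq \beta/(1+\beta)$. This proves \eqref{crit}.
\end{proof}

In each row of the following table, the last two entries add up to less than $p$, so \eqref{crit} fails.
\begin{equation}\label{table}
\begin{array}{ccccc}
\hline
\text{Row} & p & \beta & \beta/(1+\beta) & h_\beta(p)\\
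\hline
1 & 7/16 & 3/8 & 3/11 & 81/529\\
2 & 2/5 & 1/3 & 1/4 & 1/7\\
3 & 1/3 & 1/4 & 1/5 & 1/9\\
4 & 21/100 & 1/7 & 1/8 & 79/1108\\
\hline
\end{array}
\end{equation}
We say that a row {\em applies} to $G$ if $\gamma(c)-c\geq pv$ and $\beta(G)\leq\beta$. By Proposition \ref{criterion}, no row applies to a counterexample.

\section{The graphs with $\mu\geq 2$ are Hamiltonian}\label{sec:mu2}

\begin{prop}\label{mu2}
Every connected $(v,k,\lambda,\mu)$-SRG with $\mu\geq 2$ is Hamiltonian.
\end{prop}
\begin{proof}
Assume that $G$ is a counterexample with $\mu\geq 2$. Using Lemma \ref{reduce}, we show that some row of \eqref{table} applies. We have three cases.

\medskip
\noindent 1. $\mu\geq 4$.

Let $t=\lceil (k-1)/\mu\rceil$, so that $t\leq c$. The right side of \eqref{incl} is a concave quadratic in $t$ with its maximum at $k/\mu+1/2$. Our $t$ is at least as close to this point as $(k-1)/\mu$ is. Therefore
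\begin{equation*}
\gamma(c)\geq\gamma(t)\geq \frac{(k-1)(k+\mu+1)}{2\mu}
=\frac12\left(2+k+\frac{k(k-1)}{\mu}\right)+\frac{k-3\mu-1}{2\mu}\geq \frac{v+1}{2},
\end{equation*}
where we used \eqref{par} and $k=\mu+rm\geq 3\mu+2$. By \eqref{cdef}, it follows that $\gamma(c)-c\geq v/2-k/4$.

Next, $(k-r)/\mu=1+r(m-1)/\mu\geq r+1$, so $v\geq (r+1)(k+m)$. This gives $v\geq 4k$ when $r\geq 3$. It does so for $r=2$ as well, since then $k=\mu+2m<3m$. Hence $\gamma(c)-c\geq 7v/16$.

If $r\geq 3$, then $\beta(G)<1/3$ by \eqref{betabnd}. If $r=2$, then $r<m\leq\mu+2$ and
\begin{equation*}
\beta(G)\leq \frac{m}{\mu+2m}\leq\frac{\mu+2}{3\mu+4}\leq \frac38.
\end{equation*}
So Row 1 applies.

\medskip
\noindent 2. $\mu=3$.

Here $r\geq 3$ and $m\geq 4$, so $k\geq 15$ and $\beta(G)<1/3$. By \eqref{incl} and \eqref{cdef},
\begin{equation*}
\gamma(c)-c\geq \frac{c(2k+1-3c)}{2}\geq\frac{(k-1)(5k+7)}{32}\geq \frac25\cdot\frac{k^2+2k+3}{3}\geq\frac{2v}{5}.
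\end{equation*}
The third inequality is equivalent to $11k^2-98k-297\geq 0$, which holds for $k\geq 15$. So Row 2 applies.

\medskip
\noindent 3. $\mu=2$.

Here $r\geq 3$ and $3\leq m\leq r+2$, so $\beta(G)<1/3$. By \eqref{incl} and \eqref{cdef},
\begin{equation}\label{mu2bnd}
\gamma(c)-c\geq c(k-c)\geq \frac{(k-1)(3k+1)}{16}.
\end{equation}

If $r,m\geq 4$, then $k\geq 18$, $\beta(G)<1/4$ and $v\leq (k^2+k+2)/2$. The right side of \eqref{mu2bnd} is at least $v/3$ because $k^2-14k-19\geq 0$. So Row 3 applies.

If $m=3$, then $k=3r+2$ and $v=(k+1)(k+3)/3$. As $v\geq 99$, we have $k\geq 17$. The right side of \eqref{mu2bnd} is at least $2v/5$ because $13k^2-158k-111\geq 0$. So Row 2 applies.

The remaining possibilities are $(r,m)=(3,4)$ and $(r,m)=(3,5)$. The first gives the parameters $(99,14,1,2)$. Then $c=4$ and $c(k-c)=40>2v/5$, so Row 2 applies. The second gives $(154,17,0,2)$, for which the multiplicity $g=476/8$ is not an integer.
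\end{proof}

\section{The graphs with $\mu=1$}\label{sec:mu1}

When $\mu=1$, the neighborhood of a coclique of size $c$ covers a smaller fraction of the graph, so we need a smaller value of $\beta(G)$. Known feasibility conditions supply it for all parameter sets but one. For the inequality $k\geq(\lambda+1)(\lambda+2)$ used below, see Bagchi \cite{Ba}. We repeat its short proof.

\begin{lem}\label{mu1par}
If $G$ is a $(v,k,\lambda,1)$-SRG with $v\geq 99$, then either $\min(r,m)\geq 7$ or $G$ is a $(400,21,2,1)$-SRG.
\end{lem}
\begin{proof}
If $\lambda=0$, then $v=k^2+1$ and $k\in\{2,3,7,57\}$ by the theorem of Hoffman and Singleton \cite{HS}. Thus $k=57$, $r=7$ and $m=8$.

Assume that $s:=\lambda+1\geq 2$. The graph is not a conference graph, so $r$ and $m$ are integers, and $m\geq 2$ since $G$ is connected and not complete. By \eqref{par}, $r=m+s-2\geq m$ and $k=sm+(m-1)^2$. We may therefore assume that $m\leq 6$.

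As $\mu=1$, the neighborhood of a vertex contains no induced path on three vertices. It is thus a disjoint union of cliques of size $s$. Hence $s$ divides $k$, and so $s$ divides $(m-1)^2$. Every edge lies in a unique maximal clique, which has size $s+1$, and the number of maximal cliques is
\begin{equation*}
\ell=\frac{vk}{s(s+1)}.
\end{equation*}
Let $N$ be the incidence matrix of vertices and maximal cliques. Then $NN^t$ is the adjacency matrix of $G$ plus $(k/s)I$. This matrix is non-singular because $k/s>m$. So $\ell\geq v$, that is, $k\geq s(s+1)$.

The pairs $(m,s)$ with $2\leq m\leq 6$, $s\geq 2$, $s\mid (m-1)^2$ and $k\geq s(s+1)$ are the following.
\begin{center}
\begin{tabular}{ccl}
\hline
$(m,s)$ & $(v,k,\lambda,\mu)$ & Comment\\
\hline
$(3,2)$ & $(91,10,1,1)$ & $v<99$\\
$(4,3)$ & $(400,21,2,1)$ & \\
$(5,2)$ & $(651,26,1,1)$ & $g=3276/10$ is not an integer\\
$(5,4)$ & $(1189,36,3,1)$ & $\ell=1189\cdot 9/5$ is not an integer\\
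$(6,5)$ & $(2806,55,4,1)$ & $\ell=2806\cdot 11/6$ is not an integer\\
\hline
\end{tabular}
\end{center}
Only the second row remains.
\end{proof}

\begin{prop}\label{mu1}
A counterexample with $\mu=1$ is a $(400,21,2,1)$-SRG.
\end{prop}
\begin{proof}
Otherwise, Lemmas \ref{reduce} and \ref{mu1par} give $r,m\geq 7$. Then $k\geq 50$ and $\beta(G)<1/7$. By \eqref{incl} and \eqref{cdef},
\begin{equation*}
\gamma(c)-c\geq\frac{c(2k-1-c)}{2}\geq \frac{(k-1)(7k-3)}{32}\geq \frac{21}{100}(k^2+1)\geq\frac{21v}{100}.
\end{equation*}
The third inequality is equivalent to $7k^2-250k-93\geq 0$, which holds for $k\geq 50$. So Row 4 of \eqref{table} applies, a contradiction.
\end{proof}

\section{The $(400,21,2,1)$-SRGs are Hamiltonian}\label{sec:400}

No graph with these parameters is known, but none has been ruled out. For such a graph, our lower bounds on $|L(a,b)|$ and $|L(b,a)|$ are too small to contradict Lemma \ref{haemersbnd} directly. We therefore rotate the paths \eqref{twopath} once more. We keep the notation of Section~\ref{sec:cycles}, except that $c$ is no longer given by \eqref{cdef}.

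\begin{lem}\label{second}
Let $G$ be a connected non-Hamiltonian strongly regular graph, and let $a,b\in U$ be distinct. Put $L=L(a,b)$, $R=L(b,a)$, $D_L=V\setminus\Gamma(L)$ and $D_R=V\setminus \Gamma(R)$. Then
\begin{equation*}
v\leq 2|D_L|+2|D_R|.
\end{equation*}
\end{lem}
\begin{proof}
Partition $V$ into $J=C[a,b^-]$, $J'=C[b,a^-]$ and $O=V\setminus V(C)$. Fix a witness for each vertex of $F(a,b)$ and for each vertex of $F(b,a)$. For $y\in L$ and $y'\in R$, let $P(y,y')$ be the long path from $y$ to $y'$ constructed in the proof of Lemma \ref{twoarcs}. By that lemma, $L\subseteq D_R$.

We assign to each $z\in J\cap\Gamma(L)$ a vertex $z^*\in D_R$. Choose a neighbor $y=w^-\in L$ of $z$, and let $u$ be the witness for $w$. If $z=u$, put $z^*=u^+$. If $z=w$, put $z^*=w^-$. In both cases $z^*\in L\cap J$.

Otherwise, let $z^*$ be the vertex preceding $z$ on $P(y,y')$. If $J$ is ordered from $a$ to $b^-$, this vertex can be read off from the path as follows.
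\begin{enumerate}
\item If $w\in V(C)$, then $z^*=z^+$ when $z$ comes before $w$, and $z^*=z^-$ when $z$ comes after $w$. (If $w=b$, every vertex of $J$ comes before $w$.)
\item If $w\notin V(C)$, then $z^*=z^+$ when $z$ comes before $u$, $z^*=y$ when $z=u^+$, and $z^*=z^-$ when $z$ comes after $u^+$.
\end{enumerate}
In particular, $z^*$ does not depend on $y'$. Applying (R2) for every $y'\in R$ shows that $z^*\in D_R$.

In all cases, either $z^*$ lies in $J$ and is next to $z$ on $C$, or $z^*$ lies in $O$ and $z$ is the successor of its witness. So a vertex of $J$ is used as $z^*$ at most twice, and a vertex of $O$ at most once. This gives the first of the following inequalities. The second follows by exchanging $a$ and $b$.
\begin{align}
|J|&\leq |D_L\cap J|+2|D_R\cap J|+|D_R\cap O|,\label{J1}\\
|J'|&\leq |D_R\cap J'|+2|D_L\cap J'|+|D_L\cap O|.\label{J2}
\end{align}

Next, no vertex $y=w^-$ of $L$ has a neighbor in $H$. If $y\in O$, this holds because $y$ lies in another component of $G\setminus V(C)$. If $y\in U$, then $w=y^+$ and the successor of its witness would be adjacent vertices of $U^+$, contrary to Lemma \ref{attach}. The same holds for $R$.

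Thus a vertex of $O$ adjacent to both $y\in L$ and $y'\in R$ would not lie on $P(y,y')$, which contradicts (R1). Hence $O\subseteq D_L\cup D_R$, and
\begin{equation}\label{J3}
|O|\leq |D_L\cap O|+|D_R\cap O|.
\end{equation}
Adding \eqref{J1}, \eqref{J2} and \eqref{J3} proves the lemma.
\end{proof}

\begin{prop}\label{400}
Every $(400,21,2,1)$-SRG is Hamiltonian.
\end{prop}
\begin{proof}
Assume that $G$ has these parameters and is not Hamiltonian. We have $r=5$, $m=4$ and $\beta(G)=9/41$. Lemma \ref{haemersbnd} says that if $A$ and $B$ are unjoined and $|A|\geq t$, then
\begin{equation*}
|B|\leq f(t):=\left\lfloor\frac{81(400-t)}{4t+81}\right\rfloor .
\end{equation*}
We will use the values $f(89)=57$, $f(88)=58$, $f(61)=84$ and $f(48)=104$. By \eqref{incl}, $\gamma(5)\geq 95$, $\gamma(6)\geq 111$ and $\gamma(7)\geq 126$.

Choose distinct vertices $u_1,\dots,u_{21}$ of $U$ in this order on $C$. Let $a=u_1$ and $b=u_{11}$, and define $L$, $R$, $D_L$ and $D_R$ as in Lemma \ref{second}.

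Apply Lemma \ref{key} to $u_1,\dots,u_{11}$ with $d=6$ and $c=5$. Then $|A|\geq 89$, so
\begin{equation*}
|L|\geq 111-6-f(89)=48.
\end{equation*}
Apply it to $u_{11},\dots,u_{21},u_1$ with $d=7$ and $c=5$. Then $|A|\geq 88$, so
\begin{equation*}
|R|\geq 126-7-f(88)=61.
\end{equation*}

By definition, $L$ and $D_L$ are unjoined, and so are $R$ and $D_R$. Hence $|D_L|\leq f(48)=104$ and $|D_R|\leq f(61)=84$. Lemma \ref{second} now gives $400\leq 2(104+84)=376$, a contradiction.
\end{proof}

Propositions \ref{mu2}, \ref{mu1} and \ref{400} show that there is no counterexample. This proves Theorem \ref{main}.

\section{Final Remarks}\label{sec:final}

We have shown that the Petersen graph is the only connected strongly regular graph without a Hamiltonian cycle. The proofs of Lemmas \ref{twoarcs}, \ref{key} and \ref{second} do not use strong regularity. They can be applied to any highly connected graph for which one can bound the neighborhoods of cocliques from below and the sizes of unjoined sets from above.

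A natural next question is whether every primitive strongly regular graph, other than the pentagon and the Petersen graph, has a Hamiltonian path between any two of its vertices. One may also ask how many edge-disjoint Hamiltonian cycles a strongly regular graph must contain. This is related to the conjecture of Cioab\u{a}, Guo and Haemers \cite{CGH} that every connected strongly regular graph of even order, other than the Petersen graph, has a $1$-factorization.

Pyber \cite{Py} conjectured that only finitely many connected distance-regular graphs are not Hamiltonian. The analogue of Theorem \ref{BMthm} for these graphs was proved by Brouwer and Koolen \cite{BK}, so the first step of our argument is available. However, for larger diameter the neighborhood of a coclique of size about $k/4$ may be only a small part of the graph, and further ideas will be needed.

\end{document}
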